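\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\la}{\lessapprox}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Central Limit Theorem without Detailed Balance]
{Nonequilibrium Central Limit Theorem for a Tagged Particle in Exclusion Processes without Detailed Balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the hydrodynamic limit and a nonequilibrium functional central limit theorem for the density, the current and a tagged particle, for every sufficiently small, finite-range, reflection symmetric perturbation of the rates of nearest-neighbor symmetric exclusion on $\bb Z$. The perturbation stays fixed in the scaling limit. The dynamics need not be reversible, gradient or attractive, and no invariant measure is used.
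\end{abstract}

\maketitle

\section{Introduction}

A particle which cannot overtake its neighbors moves only when mass is transported along the line. Describing its fluctuations out of equilibrium therefore requires a central limit theorem around the hydrodynamic limit. Such a theorem is expected for diffusive lattice gases in general, with a limit which depends on the microscopic rules only through two transport coefficients \cite{sp,kms}.

For symmetric simple exclusion in equilibrium, the central limit theorem for the tagged particle is due to Arratia \cite{a}; functional versions are in \cite{ps,ts}. Jara and Landim \cite{jl} proved it out of equilibrium. Their argument relies on the closed linear equations satisfied by the correlations of this particular model.

Beyond such models, nonequilibrium fluctuations were obtained by Chang and Yau \cite{cy} for Ginzburg--Landau dynamics and by Jara and Menezes \cite{jm} for weakly asymmetric exclusion. Landim and Sethuraman \cite{ls} recently treated reversible gradient exclusion in dimension $d\le3$, and list the nongradient case as open. For reversible nongradient exclusion the hydrodynamic limit is known \cite{vy}, also with a rate \cite{fgw}. All these proofs compare the process with an explicit measure, and a generic change of the rates, however small, leaves no such measure. Yang \cite{y} treats general speed changes whose strength vanishes in the limit. Other results without explicit invariant measures concern attractive systems on the Euler scale \cite{bgrs} and the spreading of energy in coupled maps \cite{bk2}.

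Here we show that the theorem of Jara and Landim holds, in functional form and with renormalized coefficients, in a whole neighborhood of symmetric exclusion. The only structural assumption is symmetry between left and right, which rules out a net drift. To our knowledge, even the law of large numbers is not in the literature for this class.

The proof is an induction on scales, in the spirit of \cite{bk1,sz}. Reflection symmetry makes the current an odd observable. After a long time, the expectation of an odd observable is a combination of $\nabla\rho$ and $\nabla\rho^2$, which renormalize the diffusion coefficient and its derivative, plus a remainder which contracts. The size of the perturbation is used only to start the induction.

Three tools replace the invariant measure. In Section \ref{sec4} we show that the height function is an approximate viscosity solution, and deduce its regularity by the methods of Ishii and Lions \cite{il} and Krylov and Safonov \cite{ks}. As in Savin \cite{sa}, only a restricted class of test functions is available. In Section \ref{sec5} we prove that a local change of the configuration is forgotten in total variation. This is an analogue on configuration space of the large-scale regularity of Avellaneda and Lin \cite{al}. In Section \ref{sec6} we couple the process with a Gaussian one. Section \ref{sec7} closes the induction, and Sections \ref{sec8} and \ref{sec9} prove the theorems. The Appendix treats the initial scales, using the area martingale of Lacoin \cite{la}.

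\section{Notation and Results}

Fix $R_0\ge1$ and a function $c:\{0,1\}^{\bb Z}\to[1/2,3/2]$ which depends only on $\{\eta(x):|x|\le R_0\}$ and satisfies
\begin{equation}\label{sym}
c(\eta^*)=c(\eta),\qquad\text{where }\eta^*(x)=\eta(1-x).
\end{equation}
The occupation variables $\eta(x)$ and $\eta(x+1)$ are exchanged at rate $c_x(\eta)=c(\eta(x+\cdot))$. For instance, a particle may jump at rate $1+\varepsilon_0$ when the two sites behind it are occupied, and at rate $1$ otherwise. Simple exclusion is the case $c=1$.

We encode $\eta$ by a height function $h:\bb Z\to\bb Z$ with $h(x)-h(x-1)=\eta(x)$. Write $\nabla^\pm$ for the forward and backward differences, $\nabla$ for their average, and $\Delta=\nabla^+-\nabla^-$. An exchange across $(x,x+1)$, called a flip at $x$, adds $\Delta h(x)$ to $h(x)$. If $h^x$ denotes the result, the generator is
$$
Lf=\sum_x c_x\,\pi_xf,\qquad \pi_xf(h)=f(h^x)-f(h).
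$$
We write $h_t$ for the process, which is not speeded up, and $P_t$ for its semigroup. The current through $(x,x+1)$ up to time $t$ is $J_x(t)=h_0(x)-h_t(x)$. By \eqref{sym}, the dynamics commutes with the reflection $h^*(x)=-h(-x)$.

Fix $0<a<1/2$ and a profile $\rho_0:\bb R\to[a,1-a]$ with four bounded derivatives. Initially the $\eta(x)$ are independent with means $\rho_0(x/N)$, and $h_0(0)=0$. Given a diffusion coefficient $D$, define $\rho$ and $\mathfrak h$ by
\begin{equation}\label{pde}
\partial_t\rho=\partial_x\big(D(\rho)\partial_x\rho\big),\quad \rho(0,\cdot)=\rho_0,\qquad
\partial_x\mathfrak h=\rho,\quad \partial_t\mathfrak h=D(\rho)\partial_x\rho,
\end{equation}
with $\mathfrak h(0,0)=0$. Set
$$
Y^N_t(x)=N^{-1/2}\big\{h_{tN^2}(xN)-N\mathfrak h(t,x)\big\}
$$
when $tN^2$ and $xN$ are integers, and interpolate linearly. Let $\chi(\rho)=\rho(1-\rho)$.

\begin{theorem}\label{t1}
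There is $\varepsilon_0=\varepsilon_0(R_0,a)>0$ with the following property. For every $c$ as above with $\|c-1\|_\infty\le\varepsilon_0$, there are strictly positive functions $D\in C^{1,3/5}[a,1-a]$ and $\sigma\in C^{0,4/5}[a,1-a]$ such that, for every $\rho_0$, the field $Y^N$ converges in law in $C(\bb R_+\times\bb R)$, with the locally uniform topology, to the mild solution of
\begin{equation}\label{spde}
\partial_tY=\partial_x\big(D(\rho)\partial_xY\big)+\sqrt{2\sigma(\rho)}\,\dot W,\qquad
Y_0(x)=\int_0^x\sqrt{\chi(\rho_0)}\,dB.
\end{equation}
Here $\dot W$ is a space-time white noise and $B$ an independent two-sided Brownian motion.
\end{theorem}

By summation by parts, \eqref{pde} is the hydrodynamic equation and the density fluctuation field converges to $\partial_xY$. Now tag the last particle initially in $(-\infty,0]$, and let $X_t$ be its position. Let $\mathfrak u_t$ solve
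$$
\dot{\mathfrak u}_t=-\Big(\frac{D(\rho)\partial_x\rho}{\rho}\Big)(t,\mathfrak u_t),\qquad \mathfrak u_0=0.
$$

\begin{theorem}\label{t2}
Under the same assumptions, jointly with $Y^N$ and in the locally uniform topology,
\begin{gather*}
\frac1{\sqrt N}\Big\{J_{\lfloor xN\rfloor}(tN^2)+N\int_0^t(D(\rho)\partial_x\rho)(s,x)\,ds\Big\}\Longrightarrow Y_0(x)-Y_t(x),\\
\frac{X_{tN^2}-N\mathfrak u_t}{\sqrt N}\Longrightarrow-\frac{Y_t(\mathfrak u_t)}{\rho(t,\mathfrak u_t)}.
\end{gather*}
\end{theorem}

For a constant profile $\rho$, the last process has covariance
$$
\frac1{\rho^2\sqrt{\pi D}}\Big\{\chi D\big(\sqrt s+\sqrt t-\sqrt{s+t}\big)+\sigma\big(\sqrt{s+t}-\sqrt{|t-s|}\big)\Big\}.
$$
It is a fractional Brownian motion when $\sigma=\chi D$, as for simple exclusion.

\begin{remark}
The proof is unchanged if the initial law is conditioned on $\eta(0)=1$. We do not treat densities $0$ and $1$, nor perturbations of arbitrary size.
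\end{remark}

\section{The Induction on Scales}\label{sec3}

Fix a sufficiently small absolute constant $\beta>0$, and set
$$
\delta=\beta^3,\qquad\gamma=\tfrac12+\delta,\qquad\ell_t=t^{1/2+2\delta^2},\qquad M(q)=\max\{2q,q/2\}.
$$
Let $I_t=[a-1/\log t,\,1-a+1/\log t]$. Let $\mc R(\rho,t,A)$ be the set of $h$ such that
\begin{equation}\label{flat}
|h(y)-h(x)-\rho(y-x)|\le A|y-x|^\gamma
\end{equation}
whenever $|y-x|\le\sqrt t$ and $|x|,|y|\le t^2/A$. Define the following functions of the initial state $h$:
$$
u_t(x)=\bb E_h[h_t(x)],\qquad q_t=(\nabla u_t(0)-\rho)\,\Delta u_t(0),\qquad \xi_t=\sum_x\pi_0u_t(x).
$$
A \emph{quadratic} is a function $\varphi(y,v)=b_0+b_1y+b_2y^2/2+b_3v$. We say that $\mc H(t)$ holds if the following three statements do.

\smallskip\noindent\textbf{(W)} Let $\varphi$ be a quadratic with $b_3\ge M(b_2)$. Suppose that $\varphi_y\in I_t$ and $h_0\le\varphi(\cdot,0)$ on $|y|\le2\sqrt t$. Then, with probability at least $1/2$, there is no $s\le t$ such that
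$$
h\le\varphi\ \text{ on }\{\sqrt t\le|y|\le2\sqrt t\}\times[0,s],\qquad
\max_{|y|\le2\sqrt t}\{h_s(y)-\varphi(y,s)\}\ge t^{\gamma/2}.
$$

\smallskip\noindent\textbf{(C)} Let $\rho\in I_t$, and let $h,h'\in\mc R(\rho,t,t^\delta)$ agree outside an interval $J\subset[-t^{3/2},t^{3/2}]$. The total variation distance between the laws of $h_t$ and $h'_t$ is
\begin{itemize}
\item[(C1)] at most $t^{-\beta}$ after restriction to $\{x:\dist(x,J)>t^{1/2+\delta^2}\}$;
\item[(C2)] at most $t^{-3\beta/2+\beta^2}$ if $|J|\le t^{1/2-\beta}$.
\end{itemize}

\smallskip\noindent\textbf{(F)} For each $\rho\in I_t$ there are numbers $D_t,\kappa_t,\sigma_t$ with
$$
|D_t-1|+|\kappa_t|+|\sigma_t-\chi(\rho)|\le a/8-1/\log t
$$
such that, on $\mc R(\rho,t,e^{\sqrt{\log t}})$,
\begin{align}
|\partial_tu_t(0)-D_t\Delta u_t(0)|&\le t^{-0.995},\tag{F1}\\
|\partial_tu_t(0)-D_t\Delta u_t(0)-\kappa_tq_t|&\le t^{-1.15},\tag{F2}\\
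|P_t(c_0\,\xi_{t^{0.9}}^2)-2\sigma_t|&\le t^{-1/5}.\tag{F3}
\end{align}

Statement (W) assumes no regularity of the initial state. Statement (F2) is a quantitative Fick's law.

\begin{proposition}\label{step}
If $T$ is large, depending only on $R_0$ and $a$, and $\mc H(t)$ holds for $\log T\le t\le T/2$, then $\mc H(T)$ holds.
\end{proposition}

\begin{proposition}\label{base}
For every large $T_0$ there is $\varepsilon_0>0$ such that $\mc H(t)$ holds for $\log T_0\le t\le T_0$ whenever $\|c-1\|_\infty\le\varepsilon_0$.
\end{proposition}

Together they give $\mc H(t)$ for all large $t$, with $\varepsilon_0$ fixed.

\subsection*{Conventions}
In Sections \ref{sec4}--\ref{sec7} we argue along an arbitrary sequence of rates and of numbers $T\to\infty$ satisfying the hypothesis of Proposition \ref{step}. Let $\Lambda=\log^4T$ and $I=I_{3T/4}$. The endpoints of $I_T\subset I\subset I_{T/2}$ are at distances of order $\log^{-2}T$. Densities $\rho$ belong to $I$.

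A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write
$$
X\prec Y\ \text{ if }X\le T^{o(1)}Y,\qquad X\la Y\ \text{ if }X\le T^{C\beta}Y.
$$
Constants $C$ in exponents are absolute unless stated otherwise. A time is \emph{large} if it lies in $[T^\omega,T]$ for some fixed $\omega>0$. We call $h$ \emph{$t$-typical} if $h\in\mc R(\rho,t,A)$ with $A\prec1$, and $t$-typical at $x$ if $h(x+\cdot)$ is $t$-typical. A $t$-typical $h$ is $s$-typical at $x$ for $s\le t$ and $|x|\le t^{1.9}$. For any given $A\prec1$, estimates are uniform in $\rho$ and $h$.

If two copies use the same Poisson clocks, a disagreement travels a distance $d\ge Cv$ in time $v$ with probability at most $Ce^{-d/C}$. We call this \emph{finite speed}. It controls the tails of all sums over $\bb Z$ below. Our random variables have moments polynomial in $T$, so events of negligible probability may be discarded. Finally, $p_t$ is the kernel of $e^{t\Delta}$. For any difference $\nabla^k$ of order $k$,
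$$
|\nabla^kp_t(x)|\le C(1+t)^{-(k+1)/2}e^{-|x|/\sqrt{1+t}}.
$$

\section{Regularity of the Height Function}\label{sec4}

Let $Q_r(x,s)=[x-r,x+r]\times[s-r^2,s]$. All cylinders lie in $[-T^3,T^3]\times[0,T]$. A function $\psi(y,v)$ \emph{touches $h$ from above} in $Q_r(x,s)$ if $h-\psi\le(h-\psi)(x,s)+1$ there. It is \emph{$r$-admissible} if $\dist(\psi_y,I)+r|\psi_{yy}|\le\log^{-3}T$.

\begin{lemma}\label{contact}
For any initial state, the following event $\Omega$ holds w.o.p. Each site in $[-T^3,T^3]$ flips at most $\log^2T$ times in each unit time interval of $[0,T]$. Moreover, if $\log T\le r\le\sqrt T$ and an $r$-admissible $\psi$ touches $h$ from above in $Q=Q_r(x,s)$, then
\begin{equation}\label{visc}
\inf_Q\psi_v\le M\big(\sup_Q\psi_{yy}\big)+r^{\gamma-2}\log^3T.
\end{equation}
If $\psi$ touches from below, \eqref{visc} holds for $-\psi$.
\end{lemma}

\begin{proof}
The first assertion is a Poisson estimate, and the last follows from the second by reflection. For the second, replace $\psi$ by the quadratic $\varphi$ which equals $h$ at $(x,s)$, has slope $\psi_y(x,s)$ at $x$, and has $b_2=\sup_Q\psi_{yy}$, $b_3=\inf_Q\psi_v$. It also touches from above. Suppose that $m=b_3-M(b_2)>r^{\gamma-2}\log^3T$. With $t=r^2/4$, put
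$$
\tilde\varphi=\varphi+\frac m{10}(y-x)^2+\frac m2(s-v)-\frac{mt}{20}.
$$
On $[x-r,x+r]\times[s-t,s]$, this quadratic satisfies the inequality on the coefficients and the initial and lateral conditions of (W), with room to spare. Yet $h-\tilde\varphi=mt/20$ at $(x,s)$.

For a deterministic quadratic and cylinder this has probability at most $2^{-\log^2T}$. Indeed, each time the maximum of $h-\tilde\varphi$ gains $t^{\gamma/2}$, we may raise the quadratic by $t^{\gamma/2}+1$ and apply (W) again, by the strong Markov property. The bound on the number of flips confines all parameters to a polynomial range. A union bound over a grid of mesh $T^{-20}$ concludes the proof.
\end{proof}

The rest of this section is deterministic and takes place on $\Omega$. A \emph{near-maximizer} is a point at which a function is within $1$ of its supremum.

\begin{lemma}\label{barrier}
Let $\log T\le r\le\sqrt T$, and let $\psi$ be $r$-admissible on $[x_1,x_2]\times[v_0,v_1]$. Suppose that $\inf_Q\psi_v\ge M(\sup_Q\psi_{yy})$ for every cylinder $Q$ of radius at most $r$ in this rectangle. If $h\le\psi$ at time $v_0$ and within distance $r$ of the two sides, then
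$$
h\le\psi+\Lambda^{11}+\Lambda g(v-v_0),\qquad g(v)=v^{\gamma/2}+vr^{\gamma-2}.
$$
The corresponding lower bound also holds.
\end{lemma}

\begin{proof}
Otherwise take a near-maximizer $(y,v)$ of $h-\psi-\Lambda g$. It is at distance more than $r$ from the sides, and $v-v_0\ge\Lambda$ by the bound on the number of flips. On the cylinder of radius $r'=\min\{r,\sqrt{v-v_0}\}$ below it, $g'\ge(r')^{\gamma-2}/4$. This contradicts \eqref{visc}.
\end{proof}

\begin{lemma}\label{interior}
Fix $\gamma<\vartheta<1$. Suppose that $|h_v(y)-\rho y-b|\le H$ in a cylinder $Q_R$, where $R\le\sqrt T$ and $H\le R^\vartheta/\Lambda$. For $(x,s),(y,s')\in Q_{R/2}$ and $d=|y-x|+|s'-s|^{1/2}$,
$$
|h_{s'}(y)-h_s(x)-\rho(y-x)|\le\Lambda^{12}(1+d)^\gamma+CH(d/R)^\vartheta.
$$
\end{lemma}

\begin{proof}
Let $n(z,\tau)=(z^4+K^2\tau^2)^{1/4}$ and $w=K|\tau|/n^2\in[0,1]$. For $0<\lambda<1$,
$$
|\partial_\tau n^\lambda|=\lambda n^{\lambda-2}\frac{Kw}2,\qquad
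\partial_z^2n^\lambda=\lambda n^{\lambda-2}\sqrt{1-w^2}\,\big[(4-\lambda)w^2-(1-\lambda)\big].
$$
The bracket is negative for small $w$. Hence, for $K$ large, the function $\Psi=\Lambda n^\gamma+K_1H(n/R)^\vartheta$ satisfies
\begin{equation}\label{Psi}
|\Psi_\tau|-M(\Psi_{zz})\ge\mu_0\Psi/n^2,
\end{equation}
with $\mu_0>0$ independent of $K_1$. Choose $\zeta\ge0$ which vanishes on $Q_{R/2}$, is at least $3H$ outside $Q_{3R/4}$, and satisfies $R|\zeta_y|+R^2|\zeta_{yy}|+R^2|\zeta_v|\le CH$. It suffices to bound by $\Lambda^{11}$ the function
$$
h_{s'}(y)-h_s(x)-\rho(y-x)-\Psi(y-x,s'-s)-\zeta(x,s)-\zeta(y,s')
$$
on $Q_R\times Q_R$. If this fails, a near-maximizer has both points in $Q_{3R/4}$, and $n\ge\Lambda^5$ by the bound on flips. Apply Lemma \ref{contact} from above at $(y,s')$ and from below at $(x,s)$, with radius $\mu n$ for a small constant $\mu$. The test functions are admissible, since $\Psi/n+H/R\le C/\Lambda$. We get
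$$
\pm\Psi_\tau\le M(\Psi_{zz})+C\mu\Psi/n^2+CH/R^2+(\mu n)^{\gamma-2}\log^3T.
$$
This contradicts \eqref{Psi} for $\mu$ small and $K_1$ large.
\end{proof}

\begin{proposition}\label{reg}
Let $t$ be large, $1\le A\le t^\delta$, $h\in\mc R(\rho,t,A)$, and $B=(A\Lambda)^{C_0}$ with $C_0$ a large absolute constant. For $v\le t$, $|x|,|y|\le t^2/2A$ and $|y-x|\le\sqrt t$,
\begin{gather*}
|h_v(x)-h(x)|\le B(1+v)^{\gamma/2},\\
|h_v(y)-h_v(x)-\rho(y-x)|\le|y-x|^\gamma\Big(2\Lambda^{12}+B\min\{1,|y-x|/\sqrt v\}^{1/4}\Big).
\end{gather*}
\end{proposition}

\begin{proof}
For $(A\Lambda)^6\le s\le t$, apply Lemma \ref{barrier} with $r=\sqrt s$, on $[-t^2/A,t^2/A]\times[0,s]$, to
\begin{equation}\label{bar}
\psi(y,v)=h(x)+\rho(y-x)\pm4As^{\gamma/2}\Big(\sqrt{1+(y-x)^2/s}+2v/s\Big).
\end{equation}
The lateral condition follows from the bound on flips. This gives the first estimate. It also gives the hypothesis of Lemma \ref{interior} in $Q_{\sqrt s}(x,s)$, with $H=(A\Lambda)^Cs^{\gamma/2}$. That lemma, with $\vartheta=\gamma+1/4$, yields the second estimate when $|y-x|\le\sqrt v/2$ and $v$ exceeds a fixed power of $A\Lambda$. In the other cases the second estimate follows from the first.
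\end{proof}

We shall use two consequences, both valid w.o.p.
\begin{itemize}
\item[(R1)] If $h$ is $t$-typical, so is $h_v$ for all $v\le t$. If the constant $A$ of $h$ is at most a power of $\Lambda$, so is that of $h_v$.
\item[(R2)] If $B^8s\le v\le t$ and $|x|\le t^{1.9}$, then $h_v(x+\cdot)\in\mc R(\rho,s,\Lambda^{13})$. For large $s$, (F) applies on this set.
\end{itemize}
The last estimate of this section is a Harnack inequality.

\begin{lemma}\label{harnack}
Fix a small $\theta>0$, and let $T^{1/4}\le r\le\sqrt T$. Suppose that $w=b+\rho y-h$ is nonnegative in $Q_r(x,s)$ and that $w(x,s)\prec r^\gamma$. Then $w\prec r^\gamma$ for $|y-x|\le0.7r$ and $\theta^2r^2\le s-v\le0.8r^2$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$ and let $\lambda=r^{-\epsilon}$. Let $|y_0-x|\le0.8r$ and $\theta^2r^2\le s-v_0\le0.9r^2$. We claim that, for some $K=K(\theta)$,
\begin{equation}\label{weak}
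\min_{|y-y_0|\le\lambda r}w(y,v_0)\le\lambda^{-K}r^\gamma.
\end{equation}
In parabolic units in which $r=1$, let $y(v)$ move linearly from $y_0$ at time $v_0$ to $x$ at time $s$. Set
$$
\mc B=\varrho^{-k}F\Big(\frac{y-y(v)}\varrho\Big),\qquad F(z)=(1-z^2)_+^3,\qquad\varrho^2=\lambda^2+\frac{v-v_0}{100}.
$$
The inequality $\mc B_v\le-M(-\mc B_{yy})$ follows from
$$
-kF/200+C(\theta)|F'|\le\min\{2F'',F''/2\}.
$$
This holds near $|z|=1$, where $F''$ is positive and dominates $|F'|$, and it holds elsewhere for $k=k(\theta)$ large.

Return to the original units, and let $U=r^\gamma\lambda^{-2(k+5)}$ and $r_1=r\lambda^{k+5}$. On cylinders of radius $r_1$, $\mc B_v$ and $\mc B_{yy}$ vary by at most $C\lambda/r^2$. If \eqref{weak} fails with $K=3k+10$, Lemma \ref{barrier} therefore applies, with radius $r_1$, to
$$
b+\rho y-U\mc B+CU\lambda(v-v_0)/r^2.
$$
Its error term is $o(U)$, so $w(x,s)\ge U/2$. This contradiction proves \eqref{weak}.

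Since $w$ is $1$-Lipschitz in space, \eqref{weak} gives $w\le3\lambda r$ in the region considered. If $w\le S\le3\lambda r$ in such a region, then \eqref{weak} and Lemma \ref{interior}, with $\vartheta=1-\epsilon/2$, give
$$
w\le2\lambda^{-K}r^\gamma+C\lambda^{1/2}S
$$
after the sides and the bottom are moved slightly inwards. After $O(1/\epsilon)$ iterations, $w\le3\lambda^{-K}r^\gamma$. As $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Loss of Memory}\label{sec5}

Suppose that $h$ and $h'$ satisfy \eqref{flat} and differ at finitely many sites. They can be joined by a path of $\|h-h'\|_1$ flips along which \eqref{flat} holds with $A+2$. Indeed, the pointwise medians of $h-k$, $h'$, $h+k$, for $k\ge0$, are height functions satisfying \eqref{flat}. Consecutive ones differ by at most $1$, and are joined by flipping once each site where they differ. In particular, the path flips each site $x$ exactly $|h(x)-h'(x)|$ times.

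\begin{proposition}\label{mem}
Let $s$ be large, and let $|f|\le1$ depend only on the heights in a set $S$.
\begin{itemize}
\item[(a)] If $h$ is $s$-typical at $b$ and $\dist(b,S)\ge\ell_s$, then $\pi_bP_vf(h)$ is negligible for $v\le s$.
\item[(b)] If $h$ is $s$-typical at $b$, then $|\pi_bP_sf(h)|\prec s^{-3/4+\beta}$.
\item[(c)] Let $h,h'$ agree outside an interval of polynomial length, at each point of which they are $s$-typical. Then, up to a negligible error,
$$
|P_sf(h)-P_sf(h')|\prec s^{-3/4+\beta}\sum_{x:\,\dist(x,S)<\ell_s}|h(x)-h'(x)|.
$$
\item[(d)] If $S\subset[-s,s]$, and $h,h'$ are $s$-typical and agree within distance $\ell_s$ of $S$, then $P_vf(h)-P_vf(h')$ is negligible for $v\le s$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Fix $\epsilon>0$. Let $K=\lfloor T^{\epsilon\delta}\rfloor$ and $\lambda_v=v^{1/2+\delta^2}T^{2\epsilon/3}$. We claim that, for $v\ge T^\epsilon$, the laws at time $v$ started from $h$ and $h^b$, restricted to $|x-b|>\lambda_v$, are at negligible distance whenever $h$ is $v$-typical at $b$. For $v\le KT^\epsilon$ this is finite speed.

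Assume the claim at time $v$. We couple the two processes during $K$ steps of length $v$. By (R1) they remain typical. Suppose that before a step they agree outside an interval $J$. By the claim, applied along a path, we can make them agree after the step beyond distance $\lambda_v$ from $J$, w.o.p. Conditionally on these coordinates, couple maximally those beyond distance $v^{1/2+\delta^2}$. By (C1), this second coupling fails with probability at most $2v^{-\beta}$. Note that $J$ stays within distance $K\lambda_v\le v^{3/2}$ of $b$, as (C1) requires.

Since $Kv^{-\beta}$ is polynomially small, w.o.p.\ there are at most $\sqrt K/2$ failures. The disagreement then spreads by at most
$$
Kv^{1/2+\delta^2}+\tfrac12\sqrt K\lambda_v\le\lambda_{Kv}.
$$
This is the claim at time $Kv$, and a bounded number of iterations reaches any time up to $T$. Taking $\epsilon$ small proves (a) for $v\ge s^{1/4}$. For smaller $v$, use finite speed.

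(b) Let $d(v)$ be the total variation distance at time $v$ between the processes started from $h$ and $h^b$. It is nonincreasing. Let $v'=v^{1-2\beta-\delta}$. By (a), the states at time $v'$ can be coupled so that, up to negligible errors, they differ with probability $d(v')$, and only in an interval of length $v^{1/2-\beta}$. By (R1) and (C2), up to a negligible error,
$$
d(2v)\le d(v')\,v^{-3\beta/2+\beta^2}\le d(v')\,(v'/v)^{3/4-\beta}.
$$
Iterate from $2v=s$ until the time falls below $T^\epsilon$, and let $\epsilon\downarrow0$.

Part (c) follows by summing (a) and (b) along a path. For (d), use a path between the restrictions of $h$ and $h'$ to $[-s^2/A,s^2/A]$. Flips in $[-s^{3/2},s^{3/2}]$ are handled by (a), and all other changes by finite speed.
\end{proof}

\begin{lemma}\label{indep}
Let $s$ be large. Suppose that $S_1$ has polynomial diameter, that $h$ is $s$-typical at each of its points, and that $\dist(S_1,S_2)\ge2\ell_s$. Then the restrictions of $h_s$ to $S_1$ and $S_2$ are independent, up to a negligible error in total variation.
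\end{lemma}

\begin{proof}
We may take $S_2$ finite. Let $|F(h,h')|\le1$ depend on $h|_{S_1}$ and $h'|_{S_2}$, and let $F_v=(P_v\otimes P_v)F$. Differentiating $P_{s-v}[F_v(h,h)]$ in $v$ gives
$$
P_s[F(h,h)]-F_s(h,h)=\int_0^sP_{s-v}\Big[\sum_bc_b\,(\pi_b\otimes\pi_b)F_v(h,h)\Big]dv.
$$
Each $b$ is at distance at least $\ell_s$ from one of the two sets. The right side is therefore negligible, by (R1), Proposition \ref{mem}(a) and finite speed.
\end{proof}

We also need to apply our estimates to configurations which are only locally regular. Let $s$ be large and $8\ell_s\le r\le s$. Given $A\prec1$, call $h$ \emph{flat} if \eqref{flat} holds for $x,y\in[-r,r]$ with $|y-x|\le\sqrt s$. Let $\hat h$ equal $h$ on $[-r,r]$ and repeat these increments periodically. If $h$ is flat, then $\hat h\in\mc R(\rho,s,2A)$.

\begin{lemma}\label{local}
Let $|f|\le1$ depend on the heights in $[-r/4,r/4]$, and let $F_v(h)=(P_vf)(\hat h)$ for $v\le s$. For flat $h$, up to negligible errors,
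$$
\pi_bF_v(h)=(\pi_bP_vf)(\hat h),\qquad LF_v(h)=\partial_vF_v(h).
$$
Consequently, if $f\ge0$ and $E$ is the event that the process stays flat during $[0,s]$, then, up to negligible errors,
$$
0\le P_sf(\hat h)-\bb E_h[f(h_s);E]\le\bb P_h[E^c].
$$
\end{lemma}

\begin{proof}
The first identity follows from Proposition \ref{mem}(d). For $|b|\ge r/2$ both of its sides are negligible, while $c_b(h)=c_b(\hat h)$ for $|b|<r/2$. This gives the second identity. Now apply Dynkin's formula to $F_{s-v}(h_v)$, stopped when flatness fails.
\end{proof}

\section{Gaussian Approximation}\label{sec6}

In this section $T^{1/4}\le t\le T$ and $h$ is $t$-typical. By (R2), (F1) and the Markov property,
\begin{equation}\label{lin}
|\partial_vu_v(x)-D_s\Delta u_v(x)|\le2s^{-0.995}\qquad(s\ge T^\delta,\ \ sT^\delta\le v\le t,\ \ |x|\le t^{1.9}).
\end{equation}

\begin{lemma}\label{mean}
Let $t^{0.85}\le s_1\le t^{0.95}$ and $D=D_{s_1}$. For $k\le2$ and $|x|\le t^{1.8}$,
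$$
|\nabla^k(u_t-p_{Dt}*h)(x)|\la t^{1/4-k/2-1/80}.
$$
\end{lemma}

\begin{proof}
At time $v_0=s_1T^\delta$, Proposition \ref{reg} gives $|u_{v_0}-p_{Dv_0}*h|\la s_1^{1/4}$. By Duhamel's formula and \eqref{lin}, the left side is $\la t^{-k/2}(s_1^{1/4}+ts_1^{-0.995})$.
\end{proof}

\begin{lemma}\label{resp}
Let $w_v=\pi_0u_v$. There is $\Theta(v)\in[v/2,2v]$, independent of $h$, such that for $v\le v'\le t$ and $k\le2$,
\begin{gather*}
\|w_v\|_1\la1,\qquad|\xi_{v'}-\xi_v|\la(1+v)^{-0.245},\\
\|\nabla^k(w_v-\xi_v\,p_{\Theta(v)})\|_\infty\la(1+v)^{-(k+1)/2-0.245}.
\end{gather*}
The mass of $|w_v|$ outside $[-2\ell_t,2\ell_t]$ is negligible.
\end{lemma}

\begin{proof}
For $v\ge T^{3\delta}$ let $\tilde D(v)=D_s$, where $s$ is the largest power of two below $vT^{-\delta}/2$. For smaller $v$ let $\tilde D(v)=1$. Then
$$
\partial_vw_v=\tilde D(v)\Delta w_v+S_v,\qquad S_v(x)=\pi_0P_vf_x,\quad f_x=(c_x-\tilde D(v))\Delta h(x).
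$$
By \eqref{lin}, $|P_{v/2}f_x|\la v^{-0.995}$ on typical states. Apply Proposition \ref{mem}(b) during the other half of the time, and Proposition \ref{mem}(a) to $f_x$. We find that
$$
\|S_v\|_\infty\la(1+v)^{-1.745},
$$
and that $S_v$ has negligible mass outside an interval $|x|\la\sqrt{1+v}$. For $v<T^{3\delta}$ both facts follow from finite speed.

Since $w_0=\Delta h(0)\mb 1_{\{0\}}$ and $\partial_v\xi_v=\sum_xS_v(x)$, the first two estimates follow. For the third, let $\Theta(v)=\int_0^v\tilde D$ and use Duhamel's formula. For a source at $(y,z)$ with $z\le v/2$, replace the kernel by $p_{\Theta(v)}$. After $k$ differences this costs $C(|y|+\sqrt z)v^{-(k+2)/2}$ per unit mass, for a total $\la v^{0.255-(k+2)/2}$. Sources at times $z\ge v/2$ contribute $\la v^{-1.745}v^{1-k/2}$. The last assertion follows from Proposition \ref{mem}(a).
\end{proof}

Together with (F3) and (R2), the lemma gives
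\begin{equation}\label{noise}
|P_v(c_0\xi_{v'}^2)-2\sigma_s|\la s^{-1/5}\qquad(s\ge T^\delta,\ \ sT^\delta\le v\le t,\ \ s^{0.9}\le v'\le t).
\end{equation}

\begin{proposition}\label{gauss}
Let $t\ge T^{1/3}$, $t^{0.89}\le s_1\le t^{0.91}$, $D=D_{s_1}$ and $\sigma=\sigma_{s_1}$. For $|x|\le t^{7/4}$, w.o.p.,
\begin{equation}\label{conc}
|h_t(x)-p_{Dt}*h(x)|\le t^{\gamma/2-\delta/500}.
\end{equation}
Moreover, $h_t$ can be coupled with independent Brownian motions $(W(y))_{y\in\bb Z}$ so that, for these $x$ and $\alpha=10^{-4}$,
\begin{equation}\label{ga}
\bb E\big|h_t(x)-p_{Dt}*h(x)-Z_t(x)\big|^2\le t^{1/2-2\alpha},\qquad
Z_t=\sqrt{2\sigma}\int_0^tp_{D(t-v)}*dW_v.
\end{equation}
\end{proposition}

\begin{proof}
Let $m=\lfloor t^{1/1600}\rfloor$, $n=m^8$ and $s=t/n$. Let $X_k$ be $h_{(k+1)s}$ minus its conditional mean given the past at time $ks$. By Lemma \ref{mean} at time $s$, w.o.p.,
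\begin{equation}\label{dec}
h_t(x)=p_{Dt}*h(x)+\sum_{k<n}p_{D(n-k-1)s}*X_k(x)+O(t^{0.245}).
\end{equation}
By Proposition \ref{reg}, $|X_k|\prec s^{\gamma/2}$ w.o.p. By Lemma \ref{indep}, its restrictions to sets at mutual distance $2\ell_s$ may be treated as conditionally independent.

Cut $\bb Z$ into intervals of length $2\ell_s$, and apply Azuma's inequality in \eqref{dec} separately to the even and the odd ones. The sum of the squared bounds on the terms is
$$
\prec s^\gamma\Big(1+\sum_{1\le j<n}\frac{\ell_s}{\sqrt{js}}\Big)\le Cs^{\delta+2\delta^2}\sqrt t.
$$
Since $s$ is of order $t^{0.995}$, this proves \eqref{conc}.

For an interval $K$, the conditional variance of $\sum_{y\in K}X_k(y)$ is
$$
\int_0^s\sum_bP_{s-v}\Big[c_b\Big(\sum_{y\in K}\pi_bu_v(y)\Big)^2\Big](h_{ks})\,dv.
$$
If $b$ is farther than $2\ell_s$ from the endpoints of $K$, the inner sum is, up to a negligible error, a translate of $\xi_v$ for $b\in K$ and zero otherwise. It is always $\la1$. By \eqref{noise}, if $|K|$ is of order $m\sqrt s$, the variance is $2\sigma s|K|$ with relative error $\la1/m$.

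Now cut $\bb Z$ into cells of length $m\sqrt s$. The \emph{core} of a cell is obtained by deleting its first $2\ell_s$ sites. Group the cells into blocks of $m^2$ cells, so that a block has length $\sqrt t/m$. Let $S_{k,i}$ be the sum of $X_k$ over the cores of the $i$-th block. It is a sum of $m^2$ independent terms, each $\la\sqrt m$ times its standard deviation. By the Berry--Esseen theorem in $L^1$, its normalized law is at Wasserstein distance $\la m^{-1/2}$ from the standard Gaussian. Interpolating with the fourth moment, the quantile coupling has mean square error $\la m^{-1/3}$.

Perform these couplings successively in $k$. Construct $W$ so that the resulting Gaussian variables are the normalized sums of its increments over the same cores and time steps. The coupling errors are orthogonal.

It remains to compare \eqref{dec} with $Z_t$. For any $g$, the conditional variance of $\sum_yg(y)X_k(y)$ is $\la s\|g\|_2^2$, and the same holds for the increments of $W$. Thus the last $t/m$ units of time contribute a variance $\la\sqrt{t/m}$, and the sites outside the cores contribute $\la\sqrt t/m$. At earlier times, replacing the kernel by a constant on each block and time step costs $\la\sqrt t/m$. The coupling errors contribute $\la\sqrt t\,m^{-1/3}$. This proves \eqref{ga}.
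\end{proof}

\section{Proof of the Induction Step}\label{sec7}

We verify (C), (F) and (W) at time $T$.

\subsection*{Proof of (C)}
The difficulty is to match the two processes approximately near $J$ while keeping them exactly equal far from $J$. By (R2), at any time $v\in[T^{1/4},T]$ both are w.o.p.\ $vT^{-C_1\delta}$-typical at all $|x|\le T^{1.9}$, for an absolute $C_1$. Put
$$
n=\lfloor T^{\alpha/4}\rfloor,\qquad v_0=T^{1+C_1\delta}/n,\qquad s'=\tfrac12T^{1-C_1\delta},\qquad s=(T-v_0-s')/n.
$$
We use three stages, of durations $v_0$, $ns$ and $s'$.

\emph{First stage.} Use common clocks up to time $T^{1/4}$. Then use Proposition \ref{mem}(c), taking at time $v$ a step of length $vT^{-C_1\delta}$. There are $\la1$ steps. At time $v_0$, w.o.p., the difference $g=h'_{v_0}-h_{v_0}$ is supported within distance $\la\sqrt{v_0}$ of $J$. In the case (C2), by \eqref{flat} and Proposition \ref{reg},
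\begin{equation}\label{area}
\|g\|_1\le CT^{3/4-3\beta/2+2\delta}.
\end{equation}
Condition on the two states and reset the time to $0$.

\emph{Second stage.} Let $J_k$ be $J$ enlarged by $T^{1/2+\delta}+2k\ell_s$ on each side. Consider first one process. Let $o_k$ be the restriction of $h_{ks}$ to $J_k^c$, and let $X_k=h_{(k+1)s}-p_{Ds}*h_{ks}$, with $D,\sigma$ as in Proposition \ref{gauss} at time $s$. Up to a negligible error, $\mb 1_{J_{k+1}^c}X_k$ is a function of $(o_k,o_{k+1})$.

In step $k$, sample $W$ from the coupling \eqref{ga}, conditionally on the past and on $h_{(k+1)s}|_{J_k}$ only. Let $Z^k$ be the corresponding stochastic integral. By Lemma \ref{indep} and Proposition \ref{mem}(c), up to negligible errors, given the past, the increments of $W$ are independent of $o_{k+1}$, and the law of $o_{k+1}$ depends only on $o_k$. Thus $(W,o)$ may be taken to have a product law $\bb Q$, which is the same for both processes. Write
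$$
X_k=\mb 1_{J_k}Z^k+\mb 1_{J_{k+1}^c}X_k+G_k+E_k,
$$
where $G_k$ is $\mb 1_{J_{k+1}\setminus J_k}X_k$ minus its conditional mean. Then $\|G_k\|_1\la s^{3/4}$ w.o.p. By Lemma \ref{mean} and \eqref{ga}, $\bb E|E_k(x)|\le2s^{1/4-\alpha}$.

We absorb most of the $G_k$ in $W$. Let $t_k=(n-k-1)s$. If $t_k\ge\sqrt n\,s$, set
$$
f_k(v)=\frac2{t_k}\,\mb 1\{ns-t_k/2\le v\le ns\}\;p_{D(v-(k+1)s)}*G_k.
$$
Let $d\tilde W=dW+(2\sigma)^{-1/2}\sum_kf_k\,dv$, and define $\tilde Z^k$ from $\tilde W$. We have $\int p_{D(ns-v)}*f_k(v)\,dv=p_{Dt_k}*G_k$. The intervals $J_j$ grow faster than the heat kernel spreads, so the contribution of $f_k$ to $\tilde Z^j$ is negligible outside $J_j$. Therefore
\begin{equation}\label{rep}
h_{ns}=p_{Dns}*h_0+\sum_kp_{Dt_k}*\big(\mb 1_{J_k}\tilde Z^k+\mb 1_{J_{k+1}^c}X_k\big)+\mc E,
\end{equation}
where $\mc E$ collects the $E_k$ and the last $\sqrt n$ of the $G_k$. For any set $K$ with $|K|\la\sqrt{nT}$,
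\begin{equation}\label{err}
\bb E\sum_{x\in K}|\mc E(x)|\la n\sqrt{nT}\,s^{1/4-\alpha}+\sqrt n\,s^{3/4}\la T^{3/4-\alpha/16}.
\end{equation}
The $f_k$ are martingale differences in $k$, so
$$
\bb E\int\Big\|\sum_kf_k(v)\Big\|_2^2dv\la\sum_{j\ge\sqrt n}j^{-3/2}\le Cn^{-1/4}.
$$
The drift in each step is determined by the past. By the chain rule for relative entropy and Pinsker's inequality, the law of $(\tilde W,o)$ is at distance $\la n^{-1/8}$ from $\bb Q$.

Do the same for the second process, and couple the two pairs $(\tilde W,o)$. Outside an event of probability $T^{-\alpha/40}$, the states $h_{ns}$ and $h'_{ns}$ agree outside $J_n$, and by \eqref{rep},
\begin{equation}\label{diff}
h'_{ns}-h_{ns}=p_{Dns}*g+\mc E'-\mc E.
\end{equation}
In the case (C2), include among the $f_k$ of the second process the function $(2/ns)\mb 1\{v\ge ns/2\}\,p_{Dv}*g$. This removes $p_{Dns}*g$ from \eqref{diff}, at an additional cost $CT^{-3/4}\|g\|_1$ in probability.

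\emph{Third stage.} Apply Proposition \ref{mem}(c) at time $s'$, noting that $\ell_{s'}\le\sqrt T$. For (C1), only the sites of $J_n$ at distance at least $T^{1/2+\delta^2}/2$ from $J$ matter, and there $p_{Dns}*g$ is negligible. By \eqref{err}, the distance is at most $T^{-\alpha/50}\le T^{-\beta}$. For (C2), take $K=J_n$. By \eqref{area}, the distance is at most
$$
CT^{-3\beta/2+2\delta}+T^{-\alpha/50}\le T^{-3\beta/2+\beta^2}.
$$
This proves (C).

\subsection*{Proof of (F)}
We need two lemmas. In both, $h$ is $T$-typical.

\begin{lemma}\label{gap}
For $T^{1-2\beta}\le s\le T$, $|P_{T-s}q_s-q_T|\la T^{-1.2}$.
\end{lemma}

\begin{proof}
Differentiating $P_{T-v}q_v$ in $v$ gives
$$
P_{T-s}q_s-q_T=\int_s^T\sum_bP_{T-v}\big[c_b\,\pi_b\nabla u_v(0)\;\pi_b\Delta u_v(0)\big]dv.
$$
By Lemma \ref{resp}, up to an error $\la T^{-2.245}$, the integrand is
$$
\sum_bP_{T-v}(c_b\xi_{v,b}^2)\,(\nabla p_{\Theta(v)}\,\Delta p_{\Theta(v)})(-b),
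$$
where $\xi_{v,b}$ is the translate of $\xi_v$. The last factor is odd in $b$ and has $\ell^1$ norm $O(v^{-2})$. By \eqref{noise}, the first factor is independent of $b$ up to an error $\la(1+T-v)^{-1/5}$. Integrate in $v$.
\end{proof}

\begin{lemma}\label{expan}
Let $s=T^{1-2\beta}$ and $\ell=5\ell_s$. Let $|F|\le1$ depend only on the $\eta(x)$ with $|x|\le3\ell_s$. Put
$$
\theta_1=\ell^{1/2}(\nabla u_T(0)-\rho),\qquad\theta_2=\ell^{3/2}\Delta u_T(0).
$$
There are bounded numbers $a_0,a_1,a_2$, independent of $h$, such that
$$
P_{T-s}F=a_0+O(T^{-\beta/2+C\delta})
$$
and, if $F$ is odd under reflection,
$$
P_{T-s}F=a_1\theta_2+a_2\theta_1\theta_2+O(T^{-5\beta/2+C\delta}).
$$
\end{lemma}

\begin{proof}
By Proposition \ref{mem}, up to a negligible error, $P_sF$ is Lipschitz on typical states, with constant $\prec s^{-3/4+\beta}$, for the seminorm $\sum_{|x|\le\ell}|g(x)-g(0)|$. Extend it to a function $f$ of real-valued $g$ with the same Lipschitz constant and $|f|\le1$. If $F$ is odd, antisymmetrize $f$. Let $t=T-2s$, $s_1=T^{0.9}$ and $\mathfrak m=p_{Dt}*h$. By \eqref{ga},
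$$
P_{T-s}F=\bb Ef(\mathfrak m+Z_t)+O(T^{-\alpha/2}).
$$
The field $Z_t$ has spectral density $\sigma(1-e^{-2Dt\omega})/(D\omega)$, where $\omega(k)=2-2\cos k$. Its squared Cameron--Martin norm is thus at most $C(\|\nabla^+g\|_2^2+\|g\|_2^2/t)$. Since $\ell^2\le t$, a function on $[-\ell,\ell]$ which vanishes at $0$ has an extension of norm at most $C\|\nabla^+g\|_{\ell^2[-\ell,\ell]}$. A shift by $g$ changes $\bb Ef$ by at most this norm. By the Cameron--Martin formula,
$$
\Psi(z_1,z_2)=\bb Ef\Big(\rho x+z_1\frac x{\ell^{1/2}}+z_2\frac{x^2}{2\ell^{3/2}}+Z_t\Big)
$$
has bounded derivatives of each order.

By \eqref{flat}, $|\nabla^k(\mathfrak m-\rho x)|\prec T^{(\gamma-k)/2}$ for $k\ge1$. Taylor's formula and Lemma \ref{mean} at time $T$ give
\begin{equation}\label{theta}
|\theta_1|\le T^{-\beta/2+C\delta},\qquad|\theta_2|\le T^{-3\beta/2+C\delta},
\end{equation}
and $\bb Ef(\mathfrak m+Z_t)=\Psi(\theta_1,\theta_2)+O(T^{-5\beta/2+C\delta})$. Here the change from time $t$ to time $T$ costs a factor $s/T=T^{-2\beta}$ times the bounds \eqref{theta}. This proves the first assertion. The law of $Z_t$ is reflection invariant, so $\Psi$ is odd in $z_2$ when $f$ is odd. Then
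$$
\Psi=a_1z_2+a_2z_1z_2+O\big(|z_2|(z_1^2+z_2^2)\big),
$$
which proves the second.
\end{proof}

Keep $s=T^{1-2\beta}$, and consider
$$
F=s^{1.15}\{\partial_su_s(0)-D_s\Delta u_s(0)-\kappa_sq_s\},\qquad
F'=s^{1/5}\{P_s(c_0\xi^2_{s^{0.9}})-2\sigma_s\}.
$$
Both are bounded by $1$ on $\mc R(\rho,s,\Lambda^{13})$, and $F$ is odd. By Proposition \ref{mem}(d), on this set they agree, up to negligible errors, with functions as in Lemma \ref{expan}. By (R2), $h_{T-s}$ lies in this set w.o.p. Lemmas \ref{gap} and \ref{expan} therefore give
$$
|\partial_Tu_T(0)-D_T\Delta u_T(0)-\kappa_Tq_T|\le s^{-1.15}T^{-5\beta/2+C\delta}+T^{-1.19},
$$
where $D_T=D_s+a_1\ell^{3/2}s^{-1.15}$ and $\kappa_T=\kappa_s+a_2\ell^2s^{-1.15}$. The first term on the right is $T^{-1.15-\beta/5+C\delta}$, which proves (F2). By \eqref{theta}, $|q_T|\le T^{-1+C\delta}$, and (F1) follows.

Similarly, apply Lemma \ref{expan} to $F'$, and set $2\sigma_T=2\sigma_s+a_0s^{-1/5}$. The error is $T^{-1/5-\beta/10+C\delta}$. By Lemma \ref{resp}, replacing $\xi_{s^{0.9}}$ by $\xi_{T^{0.9}}$ costs $\la T^{-0.22}$. This proves (F3). The three coefficients have changed by $O(T^{-0.1})$, which is less than $1/\log s-1/\log T$. This proves (F).

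\subsection*{Proof of (W)}
Work on $\Omega$, and suppose that the event excluded in (W) occurs at time $s_*$. We shall find a quadratic which touches $h$ at a point near which $h$ is flat, and contradict \eqref{conc} there.

Let $M_0(q)=\max\{3q/2,2q/3\}$, so that $|q|/6\le M(q)-M_0(q)\le|q|/2$. A \emph{contact} of radius $r$ and margin $m$ is a quadratic which touches $h$ from above in some $Q_r(x,s)$, with $b_3\ge M_0(b_2)+m$ and $|b_2|\le6m$. All slopes below stay polynomially close to $I_T$, so that admissibility is automatic.

Let $r_0=\sqrt T/\Lambda^3$. By Lemma \ref{barrier}, $h-\varphi\le T^{\gamma/2}/4$ up to time $r_0^2$. A near-maximizer $(x,s)$ of $h-\varphi-T^{\gamma/2-1}v/2$ on $[-2\sqrt T,2\sqrt T]\times[0,s_*]$ thus has $s>r_0^2$ and $|x|<\sqrt T$. It gives a contact with
$$
m=\tfrac12T^{\gamma/2-1}+\tfrac16|b_2|,\qquad r=\min\{r_0,m^{-1/(2-\gamma)}\}.
$$
As $|b_2|\le T^{-1/2}$, we have $r\ge T^{1/3}$ and $\Lambda^{-5}\le mr^{2-\gamma}\le1$.

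Given a contact $\varphi$ at $(x,s)$, and a small constant $\theta$, put
$$
\psi=\varphi+\frac m8(y-x)^2+\frac m4(s-v)-\frac{mr^2}{128}\min\Big\{2,\frac{s-v}{\theta^2r^2}\Big\}.
$$
A near-maximizer $(x',s')$ of $h-\psi$ on $Q_r(x,s)$ lies in $Q_{r/2}(x,s)$, and $\psi$ touches $h$ from above in $Q_{\theta r}(x',s')$.

If $s-s'\le\theta^2r^2$, then $\psi$ is a contact there, of radius $\theta r$ and margin $m'=m/(128\theta^2)$. For $\theta$ small, $m'(\theta r)^{2-\gamma}\ge2mr^{2-\gamma}$ and $|\psi_{yy}|\le m'$. In this case we repeat the construction from the new contact. By \eqref{visc}, $m'(\theta r)^{2-\gamma}\le2\log^3T$, so there are $O(\log\log T)$ repetitions. We end with
$$
s-s'>\theta^2r^2,\qquad r\ge T^{0.3},\qquad\Lambda^{-5}\le mr^{2-\gamma}\le\Lambda.
$$
As in the proof of Lemma \ref{contact}, $\psi$ then yields a quadratic $\varphi'$ which touches $h$ from above in $Q_{\theta r}(x',s')$ and has $b'_3\ge M_0(b'_2)+3m/8$.

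By \eqref{visc}, the last contact $\varphi$ has $|b_2|+|b_3|\prec r^{\gamma-2}$. Lemma \ref{harnack} thus applies in $Q_r(x,s)$, with $\rho$ the slope of $\varphi$ at $x$. Since $s-s'>\theta^2r^2$, its conclusion covers $Q_{r/5}(x',s')$. By Lemma \ref{interior}, \eqref{flat} holds at each time in $Q_{r/10}(x',s')$, with a deterministic $A\prec1$.

Let $\tau=\lfloor r^{2-10\delta^2}\rfloor$, so that $\ell_\tau=o(r)$. By Lemma \ref{local} and \eqref{conc}, it is negligibly unlikely that the process stays flat on $[x'-8\ell_\tau,x'+8\ell_\tau]$ during $[v-\tau,v]$ while
$$
h_v(x')>p_{D\tau}*h_{v-\tau}(x')+2\tau^{\gamma/2-\delta/500}.
$$
By a union bound this holds simultaneously for all integers $x',v,\tau$ in the relevant ranges and all $\rho\in I\cap T^{-1}\bb Z$. Take $v=\lfloor s'\rfloor$. Since $\varphi'$ touches from above and $Db'_2\le M_0(b'_2)$,
$$
h_v(x')-p_{D\tau}*h_{v-\tau}(x')\ge\tfrac38m\tau-\Lambda\ge\Lambda^{-6}r^{\gamma-10\delta^2}.
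$$
This exceeds $2\tau^{\gamma/2-\delta/500}$. Hence the event excluded in (W) has negligible probability, and Proposition \ref{step} is proved. \qed

\section{Nonequilibrium Fluctuations of the Height Function}\label{sec8}

Now $c$ is fixed and $\mc H(t)$ holds for all large $t$. The estimates above are therefore available for every large $T$.

\begin{lemma}\label{coef}
There are $D\in C^{1,3/5}$ and $\sigma\in C^{0,4/5}$ such that, uniformly on $[a,1-a]$,
$$
|D_t-D|\le Ct^{-0.4},\qquad|\kappa_t-D'|\le Ct^{-0.15},\qquad|\sigma_t-\sigma|\le Ct^{-1/5}.
$$
\end{lemma}

\begin{proof}
Let $t\le T\le2t$ and $|\rho-\rho'|\le t^{-1/4}$. Start from
$$
h(x)=\big\lfloor\rho x+t^{1/4}\big(\cos(x/\sqrt t)\pm\sin(x/\sqrt t)\big)\big\rfloor.
$$
Apply $P_{T-t}$ to (F2) at $(t,\rho)$, using (R1) and Lemma \ref{gap}, and compare with (F2) at $(T,\rho')$. With $z=\nabla u_T(0)$,
$$
\big|D_t(\rho)+\kappa_t(\rho)(z-\rho)-D_T(\rho')-\kappa_T(\rho')(z-\rho')\big|\,|\Delta u_T(0)|\le3t^{-1.15}.
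$$
By Lemma \ref{mean}, $|\Delta u_T(0)|\asymp t^{-3/4}$ and $\pm(z-\rho)\asymp t^{-1/4}$. Using both signs,
$$
|\kappa_T(\rho')-\kappa_t(\rho)|\le Ct^{-0.15},\qquad
|D_T(\rho')-D_t(\rho)-\kappa_t(\rho)(\rho'-\rho)|\le Ct^{-0.4}.
$$
In the same way, (F3) and Lemma \ref{resp} give $|\sigma_T(\rho')-\sigma_t(\rho)|\le Ct^{-1/5}$. Taking $\rho'=\rho$ and summing over dyadic times gives the limits and the rates. Taking $t=|\rho-\rho'|^{-4}$ gives the regularity, and shows that $\lim\kappa_t=D'$.
\end{proof}

By (F), $D$ and $\sigma$ are positive. Extend $D$ to a function in $C^{1,3/5}(\bb R)$ with values in $[1/2,2]$, and let $\Phi'=D$. Equation \eqref{pde} has a unique bounded classical solution. It takes values in $[a,1-a]$, and on finite time intervals $\partial_x\rho$, $\partial_x^2\rho$ and $\partial_t\rho$ are bounded and H\"older continuous \cite[Chapter V]{lsu}.

\medskip\noindent{\bf Proof of Theorem \ref{t1}.}
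Fix a macroscopic time horizon $t_0$. Let
$$
T=N^3,\qquad s=N^{1.32},\qquad r=N^{0.662},\qquad R=N^{0.665}.
$$
Put $\bar h_v(x)=N\mathfrak h(v/N^2,x/N)$ and $\bar\rho=\partial_x\bar h$. We say that the process is flat at $(x,v)$ if $h_v(x+\cdot)$ is flat in the sense of Lemma \ref{local}, with density $\bar\rho_v(x)$ and with $A$ a large fixed power of $\Lambda$. Let $\hat h^{(x)}$ be the periodic extension from $[x-r,x+r]$. Define the corrected height
$$
H(x)=\bb E_{\hat h^{(x)}}[h_s(x)],
$$
a local function of $h$. Let $H_v$ be its value at $h_v$, and let $V_v=H_v-\bar h_v$.

\emph{Step 1: an equation for $V$.} At a flat point, $H(x\pm1)$ can also be computed from $\hat h^{(x)}$, up to a negligible error, by Proposition \ref{mem}(d). Proposition \ref{reg} and Lemma \ref{mean} then give
$$
|H-h|\la s^{1/4},\qquad|\nabla^\pm H-\bar\rho|\la s^{-1/4},\qquad|\Delta H|\la s^{-3/4}.
$$
By Lemma \ref{local}, (F2) and Lemma \ref{coef},
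$$
|LH-\nabla^-\Phi(\nabla^+H)|\la s^{-1.15}.
$$
Also $\partial_v\bar h=\nabla^-\Phi(\nabla^+\bar h)+O(N^{-2})$. Hence
\begin{equation}\label{V}
dV=\big\{\nabla^-\big(D(\nabla^+\bar h)\nabla^+V\big)+e+\nabla^-e'\big\}dv+d\mc M,
\end{equation}
where, at flat points,
$$
|e|\la N^{-1.518},\qquad|e'|\le C|\nabla^+V|^2\la N^{-0.66}.
$$
Elsewhere these terms are polynomially bounded. The martingale $\sum_xg(x)\mc M(x)$ has predictable bracket with density
\begin{equation}\label{br}
\sum_bc_b\Big(\sum_xg(x)\,\pi_bH(x)\Big)^2.
\end{equation}
By Lemmas \ref{local} and \ref{resp}, in a flat region $|\pi_bH(x)|\la s^{-1/2}$, and $\pi_bH(x)$ is negligible for $|x-b|>2\ell_s$. So \eqref{br} is $\la\|g\|_2^2$, and the jumps are $\la\|g\|_\infty$.

Let $G(x,v;y,v')$ be the fundamental solution of the linear part of \eqref{V}. On the macroscopic scale, its coefficient is H\"older continuous together with its first space derivative. The operator and its adjoint can thus be written in nondivergence form with H\"older coefficients. Levi's parametrix construction \cite[Chapter 1]{fr}, with $p$ in place of the Gaussian kernel, gives
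\begin{equation}\label{G}
|\nabla_x^i\nabla_y^jG(x,v;y,v')|\le Cw^{-(1+i+j)/2}e^{-|x-y|/\sqrt w},\qquad w=1+v-v',
\end{equation}
for $i,j\le2$ and $v\le t_0N^2$. The mixed differences follow from the semigroup property. By \eqref{G} and uniqueness, the rescaled kernel converges to the fundamental solution of the linear part of \eqref{spde}.

Let $g$ be the difference of the kernels at two points at parabolic distance $d\in[1,CN]$. By \eqref{G},
\begin{equation}\label{g}
\int\|g\|_1\,dv\prec dN,\qquad\int\|\nabla^+g\|_1\,dv\prec d,\qquad\int\|g\|_2^2\,dv\le Cd.
\end{equation}

\emph{Step 2: the process stays flat.} We show by induction on $k\le t_0N^2$ that, w.o.p., it is flat on $\mc D_k=\{|x|\le N^6-kN^3\}\times[0,k]$.

By Hoeffding's inequality, w.o.p.\ the increments of $h_0-\bar h_0$ over distances $d\le N^2$ are at most $\Lambda\sqrt d$, on any polynomial window. The proof of Proposition \ref{reg} applies up to time $R^2$, with $\bar h_0(y)-\bar h_0(x)$ in place of $\rho(y-x)$ in \eqref{bar} and a larger coefficient of $v$, because $|\bar h_0''|\le C/N\le R^{\gamma-2}$. This proves the claim for $k\le R^2$.

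Assume it for a larger $k$. Apply Duhamel's formula to \eqref{V} at integer points of $\mc D_k$ at distance at least $N^3/2$ from its sides. By \eqref{g}, the terms $e$ and $e'$ contribute $\la d^{1/2}N^{-0.018}$ to increments over distance $d$. The initial condition contributes $\la d^{1/2}+s^{1/4}$. The martingale, stopped when flatness fails, contributes $\la d^{1/2}$ w.o.p., by Bernstein's inequality. Thus
\begin{equation}\label{hol}
|(h-\bar h)(x,v)-(h-\bar h)(x',v')|\la d^{1/2}+s^{1/4}.
\end{equation}
Since $R^2/N\le\sqrt R$, in $Q_R(x,k)$ the height is within $\la\sqrt R$ of a plane of slope $\bar\rho_k(x)$. Apply Lemma \ref{interior} with $\vartheta=3/4$. Since $\sqrt s/R=N^{-0.005}$, it gives flatness at $(x,k)$ with constant $\Lambda^{13}$. The bound on the number of flips extends this to time $k+1$. A union bound over $k$ completes the induction.

It follows that, uniformly on macroscopic compact sets and w.o.p.,
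\begin{equation}\label{duh}
(h-\bar h)(x,v)=\sum_yG(x,v;y,0)(h_0-\bar h_0)(y)+\mc S(x,v)+o(\sqrt N),
\end{equation}
where $\mc S(x,v)=\int_0^v\sum_yG(x,v;y,v')\,d\mc M_{v'}(y)$.

\emph{Step 3: the bracket.} Let $\Gamma_b=c_b(\sum_x\pi_bH(x))^2$. By Lemmas \ref{local} and \ref{resp}, in the flat region it differs by $\la s^{-0.22}$ from the translate of $c_0\xi^2_{s^{0.9}}$ evaluated at $\hat h^{(b)}$. Up to a negligible error, the latter depends only on the heights within distance $r/4$ of $b$. By Step 2, Lemma \ref{local}, (F3) and Lemma \ref{coef}, w.o.p.,
$$
\big|\bb E[\Gamma_b(h_{v+s})\,|\,h_v]-2\sigma(\bar\rho_v(b))\big|\la s^{-1/5}.
$$
Apply Azuma's inequality along the progressions $v+js$, and integrate over $v$. W.o.p., the average of $\Gamma_b-2\sigma(\bar\rho)$ over a time interval of length $N^{1.5}$ is $\la N^{-0.09}$ in absolute value.

Let $g$ be a fixed finite linear combination of kernels $G$. Time lags below $N^{1.8}$ contribute $\la N^{0.9}$ to the integral of \eqref{br}. At larger lags, \eqref{G} allows us to replace $g(x)$ by $g(b)$, and to freeze $g$ on time intervals of length $N^{1.5}$. Hence, w.o.p., the total bracket is
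\begin{equation}\label{tot}
\int\sum_b2\sigma(\bar\rho_v(b))\,g(b,v)^2\,dv+O(N^{0.92}).
\end{equation}

\emph{Step 4: convergence.} The jumps are $o(\sqrt N)$. By \eqref{tot} and the martingale central limit theorem, applied conditionally on $h_0$, the finite-dimensional distributions of $\mc S/\sqrt N$ converge to those of the stochastic convolution in \eqref{spde}, independently of the initial state.

By \eqref{g}, \eqref{tot} and Bernstein's inequality, the increments of $\mc S$ over distances $d\ge N^{0.95}$ have $p$-th moment at most $C_pd^{p/2}$. Over smaller distances they are uniformly $o(\sqrt N)$, by Step 2. Kolmogorov's criterion gives tightness.

Finally, the first term of \eqref{duh}, divided by $\sqrt N$, converges to the solution of the noiseless equation started from $Y_0$. This follows from Donsker's theorem and the convergence of $G$, the tails being controlled by \eqref{G}. \qed

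\section{Central Limit Theorem for the Current and the Tagged Particle}\label{sec9}

\noindent{\bf Proof of Theorem \ref{t2}.}
The statement on the current follows from Theorem \ref{t1}, the identity $J_x(t)=h_0(x)-h_t(x)$ and \eqref{pde}. By the bound on the number of flips, interpolation is immaterial.

For the tagged particle we use, as in \cite{a,jl}, that the particles keep their order. Thus $X_t=\min\{x:h_t(x)=0\}$. By \eqref{pde}, $\mathfrak h(t,\mathfrak u_t)=0$. Since $h_t$ is nondecreasing in space and $\partial_x\mathfrak h\ge a$, Theorem \ref{t1} implies that $x^N_t=X_{tN^2}/N$ converges to $\mathfrak u_t$ in probability, locally uniformly. Evaluating $Y^N$ at the particle,
$$
\sqrt N\,\{\mathfrak h(t,x^N_t)-\mathfrak h(t,\mathfrak u_t)\}=-Y^N_t(x^N_t)+o(1).
$$
The left side is $\{\rho(t,\mathfrak u_t)+o(1)\}\sqrt N(x^N_t-\mathfrak u_t)$. By tightness, the right side is $-Y^N_t(\mathfrak u_t)+o(1)$ in probability, locally uniformly in $t$. \qed

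\section{Appendix}

We prove Proposition \ref{base}. First let $c=1$ and let $t$ be large. We check $\mc H(t)$ with all error bounds halved.

\emph{Statement (W).} We have $dh=\Delta h\,dv+d\mc M$, where the martingales $\mc M(y)$ are orthogonal, have unit jumps, and have brackets growing at rate at most $1$. Let $p^\circ$ be the kernel of the walk killed on $|y|\ge\sqrt t$. Since $b_3\ge b_2$, as long as the lateral condition holds,
$$
h_s(x)-\varphi(x,s)\le\sum_y\int_0^sp^\circ_{s-v}(x,y)\,d\mc M_v(y).
$$
The bracket of the right side is $O(\sqrt t)$. By Bernstein's inequality at integer times and a Poisson bound in between, its supremum is at most $t^{1/4}\log^2t$ with probability tending to $1$.

\emph{Statement (F).} Take $D_t=1$, $\kappa_t=0$ and $\sigma_t=\chi(\rho)$. The left sides of (F1) and (F2) vanish, and $\xi_v=\eta(1)-\eta(0)$. The mean occupations at time $t$ of the sites $0$ and $1$ are $\rho+O(t^{-1/4+\delta})$. For any deterministic initial state, the gradient of the mean at time $v$ is $O((1+v)^{-1/2})$. The equation for two-point correlations in the proof of \cite[Lemma 3.2]{jl} bounds the covariance of $\eta_t(0)$ and $\eta_t(1)$ by
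$$
C\int_0^t(t-v)^{-1/2}(1+v)^{-1}dv=O(t^{-1/2}\log t).
$$
This gives (F3).

\emph{Statement (C).} In the stirring coupling, disagreements follow random walks started in $J$. This gives (C1).

For (C2), join $h$ to $h'$ by a path as in Section \ref{sec5}. It has at most $t^{3/4-3\beta/2+C\delta}$ flips. It therefore suffices to couple two consecutive states $h\le h'$ with failure probability $t^{-3/4+C\delta}$. Use common clocks for upward flips, and for downward flips, at the sites where the heights agree, and independent clocks elsewhere. Order is preserved, and the area $\mc A_v=\sum_x(h'_v-h_v)(x)$ is a martingale with jumps $\pm1$, started at $1$.

The correlation inequality \cite[Proposition VIII.1.7]{li} states that $\bb E\prod_{x\in S}\eta_v(x)\le\prod_{x\in S}\bb E\eta_v(x)$ from a deterministic state, and likewise for holes. Hoeffding's bound therefore holds for sums of occupation variables. The mean heights inherit \eqref{flat} by convolution. So, except with probability smaller than any power of $t$, both copies stay in $\mc R(\rho,t,t^{2\delta})$ up to time $t$ and differ only in $[-t^{3/2},t^{3/2}]$. Stop them if this fails.

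Consider a maximal interval on which $h<h'$, of length $n$. It contains at least $\max\{1,nt^{-C\delta}\}$ sites at which $h$ can flip. If $n\le\sqrt t$, it encloses an area at most $t^{C\delta}n^{3/2}$. Hence, while $1\le\mc A\le t^{3/4}$, the area jumps at rate at least $t^{-C\delta}\mc A^{2/3}$, and $\mc A^{4/3}$ has drift at least $t^{-C\delta}$.

Let $\tau$ be the first time that $\mc A$ hits $\{0,\lceil t^{3/4}\rceil\}$. Optional stopping shows that the upper level is reached with probability at most $t^{-3/4}$, and that
$$
\bb E[\tau\wedge t]\le t^{C\delta}\,\bb E[\mc A_{\tau\wedge t}^{4/3}]\le t^{1/4+C\delta}.
$$
Thus $\bb P[\mc A_t>0]\le t^{-3/4+C\delta}$, which proves (C2) because $\delta=\beta^3$.

\emph{Perturbation.} Fix $T_0$. Build the processes and the two couplings above for general $c$ by thinning the same Poisson clocks. For $t\le T_0$, finite speed shows that every event and expectation just considered is determined by the clocks in a bounded region, up to an arbitrarily small error. This is uniform in $c$ and in the initial states. In such a region, the construction coincides with the one for $c=1$ except with probability $O(\|c-1\|_\infty)$. Hence $\mc H(t)$ holds on $[\log T_0,T_0]$ if $\varepsilon_0$ is small. \qed

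\end{document}
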